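\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\shent}{\mathrm{H}}
\newcommand{\bet}{\beta_1^{(2)}}
\newcommand{\eps}{\epsilon}
\newcommand{\s}{\sigma}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}
\title{Entropy and orbit-equivalence for linear groups with vanishing first $\ell^2$-Betti number}
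\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a finitely generated non-amenable linear group in characteristic zero whose first $\ell^2$-Betti number vanishes. We show that Bernoulli shifts over $G$ are classified up to orbit-equivalence by entropy, and that an arbitrary orbit-equivalence between free ergodic actions of $G$ changes maximum sofic entropy by at most a constant depending only on $G$.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper proves that, for a non-amenable linear group, vanishing of the first $\ell^2$-Betti number is enough for orbit-equivalence to detect entropy. No boundedness or integrability is required of the orbit-equivalence. The theorems are stated in \S\ref{S:results}, after a review of notation and of earlier work.

\subsection{Notation}

Groups are countable and probability spaces are standard. We write $(X,\mu,T,G)$ for a probability-measure-preserving (pmp) action $g\mapsto T^g$. {\bf Free} means essentially free. Invariant null sets are discarded whenever convenient. An {\bf observable} is a measurable map from $X$ to a countable set, and it is {\bf finite} if its range is finite. A {\bf cocycle} with values in a group $\La$ is a measurable map $c:G\times X\to\La$ such that
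$$c(gg',x)=c(g,T^{g'}x)c(g',x).$$

Two actions are {\bf orbit-equivalent} (OE) if some measure-space isomorphism carries the orbits of one onto the orbits of the other. If $(X,\mu,T,G)$ and $(X,\mu,U,\La)$ are free actions with the same orbits, then the equation $U^{c(g,x)}x=T^gx$ defines the {\bf orbit cocycle} $c$.

A group is {\bf linear} if it embeds in $\GL_d(\CC)$ for some $d$. The first $\ell^2$-Betti number of $G$ is denoted $\bet(G)$.

\subsection{Entropy}

For a probability space $K$, let $\shent(K)$ be its Shannon entropy, which is infinite unless $K$ is purely atomic. The {\bf Bernoulli shift} $K^G$ is the shift action on the product space. It is {\bf non-trivial} if $\shent(K)>0$, and then it is free and ergodic when $G$ is infinite.

Sofic entropy was introduced by Bowen \cite{Bow10}. It depends on a choice of sofic approximation sequence. Following Kerr and Li \cite{KL21}, we take the largest value over all such choices and call it the {\bf maximum sofic entropy} $h(T)\in\{-\infty\}\cup[0,\infty]$. The definition is recalled in \S\ref{S:models}. We use two facts about Bernoulli shifts over an infinite group $G$.
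\begin{itemize}
\item If $G$ is sofic, then $h(K^G)=\shent(K)$ \cite{Bow10,KL11}. Finitely generated linear groups are residually finite, hence sofic.
\item If $\shent(K)=\shent(L)$, then $K^G$ and $L^G$ are measurably conjugate \cite{Sew22}.
\end{itemize}

\subsection{Orbit equivalence (the flexible cases)}

Orbit-equivalence can forget entropy completely. By the Ornstein--Weiss theorem, an infinite amenable group has only one free ergodic action up to OE \cite{OW80}. Bowen showed that a free group has only one non-trivial Bernoulli shift up to OE \cite{Bow11}.

\subsection{Quantitative orbit equivalence}

One way to recover entropy is to restrict the orbit cocycles. Austin proved that integrable OE preserves entropy for finitely generated amenable groups \cite{Aus16}. Kerr and Li proved that Shannon OE preserves maximum sofic entropy for groups with a w-normal amenable subgroup that is neither locally finite nor virtually cyclic \cite{KL21}. They observed that these groups have $\bet=0$, and asked whether their theorem extends to other groups with $\bet=0$.

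Bowen and Lin proved that bounded OE preserves the $f$-invariant of free group actions \cite{BL22}. They asked whether boundedly orbit-equivalent Bernoulli shifts over a finitely generated infinite group must have the same base entropy.

\subsection{The first $\ell^2$-Betti number}\label{S:results}

For some groups no restriction on the cocycles is needed. Popa proved that Bernoulli shifts are cocycle superrigid for infinite property (T) groups and for non-amenable products of two infinite groups \cite{Pop07,Pop08}. The same holds for $L^2$-rigid groups \cite{PS12} and for non-amenable inner amenable groups \cite{TD20}. All of these groups have $\bet=0$, and Popa asked whether this condition and non-amenability are sufficient (see \cite{BTD}). Bowen and Tucker-Drob conjectured that entropy is an OE-invariant for all Bernoulli cocycle superrigid groups, and proved this for weak Pinsker entropy \cite{BTD}.

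Together these suggest that entropy should be an OE-invariant for non-amenable groups with $\bet=0$. For linear groups we confirm this exactly for Bernoulli shifts, and up to a bounded error for all free ergodic actions. The proofs do not use cocycle superrigidity.

\begin{thm}\label{thm:bernoulli}
Let $G$ be a finitely generated non-amenable linear group with $\bet(G)=0$. Then two non-trivial Bernoulli shifts $K^G$ and $L^G$ are orbit-equivalent if and only if $\shent(K)=\shent(L)$.
\end{thm}

\begin{thm}\label{thm:main}
Let $G$ be a finitely generated non-amenable group with $\bet(G)=0$. Assume that $G$ is either finitely presented or linear. For every $d\in\NN$ there is a constant $C=C(G,d)<\infty$ with the following property. If a free ergodic pmp action $T$ of $G$ is orbit-equivalent to a free pmp action $U$ of a countable subgroup $\La\le\GL_d(\CC)$, then
$$h(T)\le h(U)+C.$$
In particular, if $G\le \GL_d(\CC)$ and $T,U$ are orbit-equivalent free ergodic actions of $G$, then $h(U)-C\le h(T)\le h(U)+C$.
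\end{thm}

\begin{remark}
Amenable groups and non-abelian free groups show that neither non-amenability nor $\bet(G)=0$ can be omitted from either theorem. The constant $C$ is given explicitly in (\ref{E:C}). We do not know whether it can be replaced by $0$.
\end{remark}

\begin{remark}
Theorem \ref{thm:bernoulli} and Austin's theorem give a positive answer to the question of Bowen and Lin for every infinite finitely generated linear group with $\bet=0$. In the non-amenable case boundedness is superfluous. Theorem \ref{thm:main} also shows that having infinite entropy is an OE-invariant of free ergodic actions of these non-amenable groups.
\end{remark}

\subsection{Related literature}

The closest analogue of Theorem \ref{thm:main} is in free probability. Shlyakhtenko, building on work of Jung, proved that the von Neumann algebra of a finitely presented sofic group with $\bet=0$ is strongly $1$-bounded \cite{Shl16}; see also \cite{HJK21}. There too, vanishing of $\bet$ gives a finite bound on a count of microstates. Gaboriau and Seward related $\bet$ to sofic entropy by counting cocycles with values in abelian groups \cite{GS15}.

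Section \ref{S:twist} needs a version for cocycles of the theorem of Boschheidgen and Jaikin-Zapirain on twisted $\ell^2$-Betti numbers \cite{BJ22}. Our proof follows their idea of trivializing the twist modulo a large prime, and uses L\"uck's estimate on small eigenvalues \cite{Luc94}.

Proposition \ref{P:rebuild} is an inequality in the spirit of the Rudolph--Weiss theorem \cite{RW00}. Recording the orbit cocycle only on a sparse set is an idea from \cite{Aus16,KL21}. Those papers need a sparse \emph{connected} graph, along which the cocycle has small entropy. We do not, because the relators will determine the cocycle up to boundedly many choices per vertex.

\subsection{Outline of the proof and paper}

Sofic entropy counts finite models of an action (\S\ref{S:models}). Let $c$ be an orbit cocycle with values in $\GL_d(\CC)$. A model with $n$ vertices gives a labeling of a finite graph by matrices. This labeling satisfies $O(n)$ polynomial equations of bounded degree, coming from finitely many relators of $G$ (\S\ref{S:hyp}).

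In \S\ref{S:twist} we show that $\bet(G)=0$ forces almost all first-order deformations of such a solution to be coboundaries. In \S\ref{S:count} we use non-amenability to eliminate the coboundaries as well. The solution then lies on an algebraic variety of dimension $o(n)$, and B\'ezout's theorem shows that there are at most $e^{Cn}$ possibilities. The constant $C$ depends on the number and length of the relators, but not on the cocycle.

In \S\ref{S:proofs} we show that models of $T$ with the same labeling give models of $U$ over the same sofic approximation. This proves Theorem \ref{thm:main}. An OE between Bernoulli shifts of different entropies could be iterated until the difference exceeds $C$, which proves Theorem \ref{thm:bernoulli}. Appendix \ref{S:open} lists some open problems.

\section{Finite models}\label{S:models}

\subsection{Entropy via models}

\begin{defn}[Models]
Let $(X,\mu,T,G)$ be a pmp action of an infinite group. Let $Q\subset G$ be finite, let $\psi$ be a finite observable, and let $\delta>0$. A {\bf $(Q,\psi,\delta)$-model} is a pair of maps $\s:G\to\sym(V)$ and $\xi:V\to X$, where $V$ is a non-empty finite set, with two properties. First, the distribution of $\psi\circ\xi$ under the uniform measure is within $\delta$ of $\psi_*\mu$ in $\ell^1$. Second, for all $g,g'\in Q$, each of the conditions
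$$\s(gg')v=\s(g)\s(g')v,\qquad \s(g)v\ne\s(g')v\ \ (\text{if } g\neq g'),\qquad \psi(\xi(\s(g)v))=\psi(T^g\xi(v))$$
fails for at most $\delta|V|$ vertices $v\in V$.
\end{defn}

For a finite observable $\phi$, put
$$h(T,\phi)=\inf_{Q,\psi,\delta}\ \sup_{\s}\ \frac1{|V|}\log\#\{\phi\circ\xi:\ (\s,\xi)\text{ is a $(Q,\psi,\delta)$-model}\},$$
where $\log0=-\infty$. Then $h(T)=\sup_\phi h(T,\phi)$. This restates Kerr's definition by finite partitions \cite{Ker13}, maximized over sofic approximations as in \cite[\S2.5]{KL21}. Indeed, a Boolean homomorphism from a finite algebra of subsets of $X$ to the subsets of $V$ assigns an atom to each $v$, and $\xi(v)$ is a point of that atom.

We say that a property holds for {\bf good models} if there is a triple $(Q,\psi,\delta)$ such that it holds for every $(Q,\psi,\delta)$-model. Any finite list of such properties holds simultaneously for good models.

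For $0<\eps<1/2$ put $\vartheta_N(\eps)=-\eps\log\eps-(1-\eps)\log(1-\eps)+\eps\log N$. At most $\exp(\vartheta_N(\eps)|V|)$ maps from $V$ to an $N$-element set differ from a given one in at most $\eps|V|$ places. Note that $\vartheta_N(\eps)\to0$ as $\eps\to0$.

\subsection{Edge labelings}

Now let $G$ have a finite symmetric generating set $S$ with $e\notin S$. Let $F$ be the free group with one basis letter for each element of $S$, and let $w\mapsto\bar w$ be the natural map $F\to G$. Every element of $G$ is represented by a {\bf positive} word, that is, a product of basis letters.

A family $\pi=(\pi(s))_{s\in S}$ of permutations of a set $V$ extends to an action $w\mapsto\pi_w$ of $F$. We regard $(s,v)\in S\times V$ as an edge from $v$ to $\pi(s)v$. An {\bf edge labeling} $a:S\times V\to\La$ extends uniquely to $F\times V$ so that
$$a(ww',v)=a(w,\pi_{w'}v)\,a(w',v).$$
Thus $a(w,v)$ is the product of the labels along the walk that starts at $v$ and reads $w$. A model $(\s,\xi)$ and a cocycle $c$ determine the permutations $(\s(s))_{s\in S}$ and the labeling
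$$a_\xi(s,v)=c(s,\xi(v)).$$

\begin{lem}\label{L:basic}
Let $\psi$ be an observable, $c$ a cocycle with values in a countable group, $w\in F$ and $\eps>0$. In good models the distribution of $\psi\circ\xi$ is within $\eps$ of $\psi_*\mu$. Moreover, all but $\eps|V|$ vertices $v$ satisfy the following:
\begin{enumerate}
\item $\s_wv=\s(\bar w)v$, and this equals $v$ if and only if $\bar w=e$;
\item $\psi(\xi(\s_wv))=\psi(T^{\bar w}\xi(v))$;
\item $a_\xi(w,v)=c(\bar w,\xi(v))$.
\end{enumerate}
\end{lem}

\begin{proof}
Item (1) follows from the definition by induction on the length of $w$. Merging all but finitely many values of $\psi$ into one value of small measure reduces (2), and the statement about distributions, to the case of a finite observable. That case follows from the definition and (1). For (3), apply (2) to the observables $c(s,\cdot)$ at each step of the walk and use the cocycle identity.
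\end{proof}

\begin{lem}\label{L:approx}
Let $\omega,\omega'$ be finite observables, where $\omega$ has $N$ values, and let $\eps<1/4$. Suppose that, off a set of measure less than $\eps$, $\omega$ equals a function of finitely many translates $\omega'\circ T^g$. Then $h(T,\omega)\le h(T,\omega')+\vartheta_N(2\eps)$.
\end{lem}

\begin{proof}
In good models, Lemma \ref{L:basic} shows that $\omega\circ\xi$ differs in at most $2\eps|V|$ places from a map determined by $\s$ and $\omega'\circ\xi$.
\end{proof}

\section{Standard hypotheses and notation}\label{S:hyp}

A {\bf relator} is a non-empty positive word $r$ with $\bar r=e$. Fix a finite set $R$ of relators. Let $\pi$ be a family of permutations of $V$, let $E$ be a finite-dimensional vector space, and let $b:S\times V\to\GL(E)$ be an edge labeling. Define a linear map $J(\pi,b):E^{S\times V}\to E^{R\times V}$ by
\begin{equation}\label{E:J}
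\big(J(\pi,b)\theta\big)(r,v)=\sum_{i=1}^{n}b(w_{i-1},v)^{-1}\,\theta(s_i,\pi_{w_{i-1}}v),
\end{equation}
where $r=s_n\cdots s_1$ and $w_i=s_i\cdots s_1$. When $E$ is one-dimensional and $b\equiv1$ we write $J(\pi)$. Taking for $\pi$ the left translations of $G$ gives a bounded operator
$$J_G:\ell^2(S\times G)\to\ell^2(R\times G)$$
that commutes with right translations. Let $\dim_G$ denote von Neumann dimension.

\begin{lem}\label{L:relators}
Let $G$ be infinite and finitely generated with $\bet(G)=0$. If $G$ is finitely presented or linear, then there is a finite set $R$ of relators such that
\begin{equation}\label{E:star}
\dim_G\ker J_G=1.
\end{equation}
\end{lem}

\begin{proof}
Write $Z_R=\ker J_G$. As $R$ increases to the set of all relators, $Z_R$ decreases to the space $Z$ of square-summable functions of the form $\theta(s,g)=u(sg)-u(g)$, with $u:G\to\CC$ arbitrary. It is standard that $\dim_GZ=1+\bet(G)$; see \cite{Luc02}. Hence $\dim_GZ_R$ decreases to $1$.

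If $G$ is finitely presented, then $Z_R=Z$ once $R$ contains a set of defining relators and all relators of length two.

Suppose that $G$ is linear. By Cassels' embedding theorem \cite{Cas76}, the finitely generated ring containing its matrix entries embeds in the $p$-adic integers $\ZZ_p$ for some odd prime $p$. So a subgroup $G_0$ of finite index in $G$ lies in the kernel of $\GL_d(\ZZ_p)\to\GL_d(\FF_p)$ for some $d$. Farkas and Linnell proved the Atiyah conjecture for this congruence subgroup \cite{FL06}: kernels of matrices over its rational group ring have integer von Neumann dimension. The same is then true for $G_0$. Therefore
$$\dim_GZ_R=[G:G_0]^{-1}\dim_{G_0}Z_R\in[G:G_0]^{-1}\ZZ,$$
and the limit $1$ is attained.
\end{proof}

\begin{defn}
In \S\S\ref{S:twist}--\ref{S:count} we work under the following {\bf standard hypotheses}. The group $G$ is non-amenable and $S$ is a finite symmetric generating set. The finite set $R$ of relators satisfies (\ref{E:star}), and $D\ge2$ bounds the lengths of its elements. The action $(X,\mu,T,G)$ is free and ergodic.
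\end{defn}

\section{The linearized relators}\label{S:twist}

The aim of this section is to show that (\ref{E:star}) persists on finite models after twisting by a cocycle. The cocycle need not be unitary or bounded.

\begin{prop}\label{P:twist}
Let $c$ be a cocycle with values in a countable subgroup of $\GL_m(\CC)$, and let $\eps>0$. Then good models satisfy
$$\dim\ker J(\s,a_\xi)\le(1+\eps)m|V|.$$
\end{prop}

\subsection{Three estimates}

Say that permutations $\pi$ of a finite set are {\bf $(\ell,\delta)$-close to $G$} if the following holds for each $w\in F$ of length at most $\ell$. The proportion of points fixed by $\pi_w$ is at least $1-\delta$ when $\bar w=e$, and at most $\delta$ when $\bar w\ne e$.

\begin{lem}\label{L:three}
Let $\eps>0$.
\begin{enumerate}
\item There are $\ell,\delta$ such that $\dim\ker J(\pi)\le(1+\eps)|V|$ whenever the permutations $\pi$ of $V$ are $(\ell,\delta)$-close to $G$.
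\item Given $q\in\NN$ and $B\ge1$, there is $k$ such that $P(t)=(1-t/B^2)^k$ satisfies
$$\dim\ker M\le\tr P(M^*M)\le\dim\ker M+\eps n$$
for every matrix $M$ with $n$ columns, entries in $q^{-1}\ZZ$ and norm at most $B$.
\item Let $M$ be an integer matrix with $n$ columns whose rows have Euclidean norm at most $D$, and let $p$ be prime. Then
$$\dim_{\FF_p}\ker M\le\dim_\QQ\ker M+n\log D/\log p.$$
\end{enumerate}
\end{lem}

\begin{proof}
(1) The operators $J(\pi)$ and $J_G$ have norm at most $B=D|R|$. Let $P(t)=(1-t/B^2)^k$. By (\ref{E:star}), the von Neumann trace of $P(J_G^*J_G)$ is less than $1+\eps$ for large $k$. The number $|V|^{-1}\tr P(J(\pi)^*J(\pi))$ is a fixed finite linear combination of proportions of fixed points. So it too is less than $1+\eps$ for suitable $\ell,\delta$, and it bounds $|V|^{-1}\dim\ker J(\pi)$.

(2) The product of the non-zero eigenvalues of $q^2M^*M$ is a positive integer. So for $0<t<q^{-2}$, the number of eigenvalues of $M^*M$ in $(0,t]$ is at most
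$$n\log(q^2B^2)/\log(q^{-2}t^{-1}).$$
Choose $t$ so that this is at most $\eps n/2$. Then choose $k$ so that $P(t)\le\eps/2$.

(3) Take a non-singular square submatrix of maximal size. If its rank drops by $j$ modulo $p$, then $p^j$ divides its determinant. By Hadamard's inequality, $p^j\le D^n$.
\end{proof}

\subsection{Proof of Proposition \ref{P:twist}}

\begin{proof}
We prove the bound with $5\eps$ in place of $\eps$. Take $\ell\ge D$ and $\delta\le\eps/|R|$ as in Lemma \ref{L:three}(1). Choose a finite symmetric set $A\subset\GL_m(\CC)$ such that
$$\sum_{s\in S}\mu\{x:\ c(s,x)\notin A\}<\frac{\delta}{2\ell}.$$
Call an edge {\bf tame} if its $a_\xi$-label lies in $A$, and call a walk tame if all its edges are tame. In good models, for each word $w$ of length at most $\ell$, the walk from $v$ reading $w$ is tame for all but $\delta|V|/2$ vertices $v$.

We first pass to rational matrices. The ring generated by the entries of $A$ has a homomorphism to some number field $k_0$. Applying it and restricting scalars gives a group homomorphism
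$$\kappa:\langle A\rangle\to\GL_{m'}(\QQ),\qquad m'=m[k_0:\QQ].$$
Let $b=\kappa\circ a_\xi$ on tame edges and $b=1$ on the other edges. Let $M$ be obtained from $J(\s,b)$ by replacing the block row $(r,v)$ with zero whenever the walk from $v$ reading $r$ is not tame. Neither deleting rows nor applying a ring homomorphism increases rank, and restriction of scalars multiplies rank by $[k_0:\QQ]$. Hence
\begin{equation}\label{E:special}
\frac{\dim\ker J(\s,a_\xi)}{m}\le\frac{\dim\ker M}{m'}.
\end{equation}

Next we pass to a cover. Choose a prime $p$ that divides no denominator occurring in $\kappa(A)$ and satisfies $|S|\log D/\log p<\eps$. Let $\tilde b$ be the reduction of $b$ modulo $p$. Put $V'=V\times\GL_{m'}(\FF_p)$ and
$$\s'(s)(v,y)=(\s(s)v,\ \tilde b(s,v)y),\qquad b'(s,(v,y))=b(s,v).$$
Let $M'$ be $J(\s',b')$ with zeros in the block rows that lie over the rows zeroed in $M$.

\medskip
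\noindent{\bf Claim 1}. In good models, $\dim\ker M'\le(1+3\eps)m'|V'|$.

\begin{proof}[Proof of Claim 1]
Let $w$ have length at most $\ell$. If $\s'_w$ fixes $(v,y)$, then $\s_w$ fixes $v$. Conversely, $\s'_w$ fixes $(v,y)$ if $\s_wv=v$, the walk is tame and $a_\xi(w,v)=1$. By Lemma \ref{L:basic}, $\s'$ is therefore $(\ell,\delta)$-close to $G$ in good models. Parts (1) and (3) of Lemma \ref{L:three} give
$$\dim_{\FF_p}\ker J(\s')\le(1+2\eps)|V'|.$$

Modulo $p$, the product of the $b'$-labels along a walk from $(v,y)$ to $(v_1,y_1)$ is $y_1y^{-1}$. Substitute $\theta(s,(v,y))=y\,\theta_0(s,(v,y))$ in (\ref{E:J}), and multiply the block row $(r,(v,y))$ by $y^{-1}$. This turns $J(\s',b')$ modulo $p$ into a direct sum of $m'$ copies of $J(\s')$. Reduction modulo $p$ does not increase rank, so
$$\dim_\QQ\ker J(\s',b')\le(1+2\eps)m'|V'|.$$
Finally, at most $|R|\delta|V'|\le\eps|V'|$ block rows were replaced with zero.
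\end{proof}

The matrices $M$ and $M'$ have entries in $q^{-1}\ZZ$ and norms at most $B$, where $q$ and $B$ depend only on $\kappa(A)$ and $R$. Take the polynomial $P$ from Lemma \ref{L:three}(2), with $\eps/|S|$ in place of $\eps$.

\medskip
\noindent{\bf Claim 2}. In good models, $|V|^{-1}\tr P(M^*M)\le|V'|^{-1}\tr P(M'^*M')+\eps m'$.

\begin{proof}[Proof of Claim 2]
Call $v$ regular if $a_\xi(w,v)=1$ for every word $w$ of length at most $2D\deg P$ with $\s_wv=v$. By Lemma \ref{L:basic}, good models have at most $\eps|V|/|S|$ irregular vertices.

Expand a power $(M^*M)^j$ with $j\le\deg P$. Each non-zero term in the block row of $(s,v)$ is indexed by a tame walk from $v$ of length at most $2Dj$, made of pieces of relator walks. Lifting walks gives a bijection with the terms of $(M'^*M')^j$ in the block row of $(s,(v,y))$, and this bijection preserves coefficients.

If $v$ is regular, each such closed walk has $b$-product $1$, so it lifts to a closed walk. Hence the diagonal blocks of $P(M^*M)$ at $(s,v)$ and of $P(M'^*M')$ at $(s,(v,y))$ coincide for regular $v$. All diagonal entries of both matrices lie in $[0,1]$, and the claim follows.
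\end{proof}

By Lemma \ref{L:three}(2) and the two claims,
$$\frac{\dim\ker M}{|V|}\le\frac{\tr P(M^*M)}{|V|}\le\frac{\dim\ker M'}{|V'|}+2\eps m'\le(1+5\eps)m'.$$
Together with (\ref{E:special}), this proves the proposition.
\end{proof}

\section{Counting cocycles}\label{S:count}

Put
\begin{equation}\label{E:C}
C=d^2|R|\log D+(|R|+|S|+1)\log2+\log|S|+2.
\end{equation}
Let $c$ be a cocycle with values in a countable group $\La$, and let $Y\subset X$. We say that a $T$-invariant sigma-algebra $\cF$ {\bf records $c$ on $Y$} if it contains $Y$ and all the sets
$$\{x\in Y:\ T^gx\in Y,\ c(g,x)=\la\},\qquad g\in G,\ \la\in\La.$$
The following is the key estimate of the paper.

\begin{thm}\label{thm:count}
Assume the standard hypotheses. Let $c$ be any cocycle with values in a countable group $\La\le\GL_d(\CC)$. Then there are a set $Y$ of positive measure and a $T$-invariant sigma-algebra $\cF$ recording $c$ on $Y$, such that $h(T,\omega)\le C$ for every finite $\cF$-measurable observable $\omega$.
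\end{thm}

\subsection{A normal form for cocycles}

Non-amenability is used only in the next lemma. We need the following theorem of Conley, Gaboriau, Marks and Tucker-Drob \cite{CGMT}. If almost every component of a locally finite pmp graph is infinite and not two-ended, then the graph has a measurable spanning subforest almost all of whose components are one-ended.

\begin{lem}\label{L:normal}
Let $c$ be a cocycle with values in a countable group $\La$. There are a set $Y$ of positive measure, a non-empty finite set $A\subset\La$, a measurable map $\mathsf s:X\to S$ and a cocycle $c':G\times X\to\La$ such that:
\begin{enumerate}
\item $c'(g,x)=c(g,x)$ whenever $x$ and $T^gx$ both lie in $Y$;
\item the map $f(x)=T^{\mathsf s(x)}x$ has no periodic points;
\item $c'(\mathsf s(x),x)\in A$ for $x\in Y$, and $c'(\mathsf s(x),x)=1$ for $x\notin Y$;
\item $\mu(Y)\log|A|\le1$.
\end{enumerate}
\end{lem}

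\begin{proof}
By non-amenability there is $\iota>0$ such that every finite $W\subset G$ satisfies
$$\#\{(s,g)\in S\times W:\ sg\notin W\}\ge\iota|W|.$$
Consider a measurable subgraph of the $S$-Schreier graph of $T$ that has finite components. Averaging over its components shows that the pairs $(s,x)$ it omits have total measure at least $\iota$.

Choose a finite symmetric set $A\ni1$ with $\sum_s\mu\{x:c(s,x)\notin A\}<\iota/2$. Let $\Gamma$ be the graph whose edges are the pairs $\{x,T^sx\}$ with $c(s,x)\in A$. By the previous paragraph, $\Gamma$ is not hyperfinite. Graphs whose components are finite or two-ended are hyperfinite \cite{Ada90,JKL02}. So the union $X_0$ of the infinite components of $\Gamma$ that are not two-ended has positive measure.

Take a one-ended spanning subforest of $\Gamma$ on $X_0$. Let $f_0:X_0\to X_0$ move each point one step toward the end of its tree. Every point has finitely many iterated preimages. So the sets $f_0^n(X_0)$ decrease to the empty set. Each has positive measure and is mapped into itself by $f_0$. Let $Y$ be one of them that satisfies (4).

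Define $f=f_0$ on $Y$. By ergodicity, $Y$ meets almost every orbit. For $x\notin Y$, choose measurably a neighbor $f(x)$ of $x$ in the Schreier graph that is closer to $Y$. This defines $\mathsf s$, and (2) holds.

Let $T^{g(x)}x$ be the first point of $Y$ in the sequence $x,f(x),f^2(x),\dots$. Put
$$u(x)=c(g(x),x),\qquad c'(g,x)=u(T^gx)\,c(g,x)\,u(x)^{-1}.$$
Since $u=1$ on $Y$, we obtain (1) and the first half of (3). For $x\notin Y$ we have $u(x)=u(f(x))c(\mathsf s(x),x)$, which gives the second half.
\end{proof}

\subsection{Points on varieties}

We use B\'ezout's inequality in the following form \cite[Example 12.3.1]{Ful98}. If a subset of $\CC^N$ is an intersection of finitely many varieties, then the sum of the degrees of its irreducible components is at most the product of the degrees of those varieties.

\begin{lem}\label{L:grid}
Let $W\subset\CC^N$ be an irreducible variety of degree $\Delta$ and dimension $k$. Let $\mathsf{E}$ be a set of coordinates, and let $B_0\subset\CC$ be finite and non-empty. Then the projection of $W$ to $\CC^{\mathsf E}$ contains at most $\Delta|B_0|^k$ points of $B_0^{\mathsf E}$.
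\end{lem}

\begin{proof}
Use induction on $k$. If every coordinate in $\mathsf E$ is constant on $W$, then the projection is a single point. Otherwise choose one, $z_i$, that is not constant. For each $\alpha\in B_0$, the components of $W\cap\{z_i=\alpha\}$ have dimension $k-1$ and total degree at most $\Delta$. Apply the induction hypothesis to each of them.
\end{proof}

\subsection{Proof of Theorem \ref{thm:count}}

\begin{proof}
Take $Y,A,\mathsf s,f,c'$ from Lemma \ref{L:normal}. Let $\cF$ be the smallest $T$-invariant sigma-algebra for which $1_Y$ and all the observables $c'(s,\cdot)$ are measurable. By the cocycle identity and Lemma \ref{L:normal}(1), $\cF$ records $c$ on $Y$.

For a non-empty finite set $B\subset\La$, let $\omega_B(x)$ record $1_Y(x)$ and, for each $s\in S$, either the value $c'(s,x)$ if it lies in $B$, or a symbol $*$ if it does not. Every finite $\cF$-measurable observable is approximated in measure by functions of finitely many translates of the $\omega_B$. By Lemma \ref{L:approx}, it suffices to prove that $h(T,\omega_B)\le C$ for each $B$. Fix $B$, let $B_0\subset\CC$ be the set of entries of matrices in $B$, and let $\eps>0$.

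For a model $(\s,\xi)$, write $a=a_\xi$ for the labeling given by $c'$. Define
\begin{align*}
\Phi&=\{(\mathsf s(\xi(v)),v):\ v\in V\},\\
I&=\{(r,v)\in R\times V:\ \s_rv=v\text{ and }a(r,v)=1\}.
\end{align*}
Let $Z\subset M_d(\CC)^{S\times V}$ be the algebraic set of all matrix-valued labelings $z$ such that
\begin{equation}\label{E:Z}
z(r,v)=1\ \text{ for }(r,v)\in I,\qquad z(s,v)=a(s,v)\ \text{ for }(s,v)\in\Phi.
\end{equation}
Relators are positive words, so the first group of conditions consists of at most $d^2|R||V|$ polynomial equations of degree at most $D$. The second group is linear. Clearly $a\in Z$.

\medskip
\noindent{\bf Claim 1}. In good models, the graph $(V,\Phi)$ has at most $\eps|V|$ components.

\begin{proof}[Proof of Claim 1]
This is the graph of the map $f_\xi(v)=\s(\mathsf s(\xi(v)))v$, so each component contains a cycle of $f_\xi$. Fix $j\ge1$, and let $w_j(x)$ be the word $\mathsf s(f^{j-1}x)\cdots\mathsf s(x)$. It is non-trivial in $G$ by Lemma \ref{L:normal}(2), and it takes finitely many values. By Lemma \ref{L:basic}, in good models
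$$f_\xi^j(v)=\s_{w_j(\xi(v))}v\ne v$$
for all but an arbitrarily small proportion of the vertices. So we may assume that at most $\eps|V|/2$ vertices lie on cycles of length at most $2/\eps$. There are at most $\eps|V|/2$ longer cycles.
\end{proof}

\noindent{\bf Claim 2}. In good models, every irreducible component of $Z$ that contains $a$ has dimension at most $3\eps d^2|V|$.

\begin{proof}[Proof of Claim 2]
It suffices to bound the dimension of the kernel of the Jacobian of (\ref{E:Z}) at $a$. Write $z(s,v)=a(s,v)(1+t\theta(s,v))$ with $\theta(s,v)\in M_d(\CC)$. Expanding the product gives
$$z(r,v)=a(r,v)\big(1+t\,(J\theta)(r,v)+O(t^2)\big),\qquad J=J(\s,\Ad\circ\, a),$$
where $\Ad(\la)\theta=\la\theta\la^{-1}$. Let $N$ be the space of all $\theta$ such that $J\theta$ vanishes on $I$. The kernel of the Jacobian is $\{\theta\in N:\theta|_\Phi=0\}$.

By Lemma \ref{L:basic}, in good models $I$ omits at most $\eps|V|$ elements of $R\times V$. So Proposition \ref{P:twist}, applied to the cocycle $\Ad\circ\, c'$, gives
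$$\dim N\le(1+2\eps)d^2|V|.$$

For $\eta:V\to M_d(\CC)$ define
$$\partial\eta(s,v)=a(s,v)^{-1}\eta(\s(s)v)a(s,v)-\eta(v).$$
The sum (\ref{E:J}) telescopes to
$$(J\partial\eta)(r,v)=a(r,v)^{-1}\eta(\s_rv)a(r,v)-\eta(v).$$
This vanishes on $I$, so $\partial\eta\in N$. If $\partial\eta$ vanishes on $\Phi$, then $\eta$ is determined by one value in each component of $(V,\Phi)$. By Claim 1, the restriction map $\theta\mapsto\theta|_\Phi$ therefore has rank at least $(1-\eps)d^2|V|$ on $N$. Its kernel has dimension at most $3\eps d^2|V|$.
\end{proof}

Now fix $\s$, and sort the good models $(\s,\xi)$ by three pieces of data.
\begin{itemize}
\item The map $v\mapsto(\mathsf s(x),1_Y(x),c'(\mathsf s(x),x))$, where $x=\xi(v)$. We may assume that $\xi(v)\in Y$ for at most $2\mu(Y)|V|$ vertices. By Lemma \ref{L:normal}(3) and (4), there are at most $(2|S|)^{|V|}\exp(2|V|)$ such maps.
\item The set $I$, for which there are at most $2^{|R||V|}$ choices.
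\item The set of edges whose labels lie in $B$, for which there are at most $2^{|S||V|}$ choices.
\end{itemize}
The first two items determine $Z$. Given all three, $\omega_B\circ\xi$ is determined by the matrix entries of $a$ on the edges in the third item, and these entries lie in $B_0$.

By B\'ezout's inequality, the components of $Z$ have total degree at most $D^{d^2|R||V|}$. By Claim 2 and Lemma \ref{L:grid}, each choice of data leaves at most
$$D^{d^2|R||V|}\,|B_0|^{3\eps d^2|V|}$$
possibilities for $\omega_B\circ\xi$. Hence $h(T,\omega_B)\le C+3\eps d^2\log|B_0|$. The set $B_0$ was fixed before $\eps$, so letting $\eps\to0$ finishes the proof.
\end{proof}

\section{From cocycles to entropy}\label{S:proofs}

\subsection{Rebuilding models}

\begin{prop}\label{P:rebuild}
Let $G$ be infinite and finitely generated. Let $(X,\mu,T,G)$ and $(X,\mu,U,\La)$ be free ergodic actions with the same orbits. Suppose that $\cF$ records the orbit cocycle $c$ on a set $Y$ of positive measure. Suppose also that $h(T,\omega)\le C$ for every finite $\cF$-measurable observable $\omega$. Then $h(T)\le h(U)+C$.
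\end{prop}

\begin{proof}
We first describe $U$ in terms of $Y$. Enumerate $\La$, starting with the identity $e$. Let $Y_\la$ be the set of $y\in Y$ such that $U^{\nu^{-1}\la}y\notin Y$ for every $\nu$ that precedes $\la$. Then $Y_e=Y$, and by ergodicity the sets $U^\la Y_\la$ partition $X$. So the map $(y,\la)\mapsto U^\la y$ identifies $X$, as a measure space, with
$$\hat X=\{(y,\la):\ y\in Y_\la\}.$$
For $y\in Y$, we have $U^\nu y\in Y$ if and only if some $g\in G$ satisfies $T^gy\in Y$ and $c(g,y)=\nu$. Hence $Y_\la\in\cF$.

For $t\in\La$ and $(y,\la)\in\hat X$ there is a unique pair $\gamma_t(y,\la)=(g,\la')\in G\times\La$ such that
$$U^t(y,\la)=(T^gy,\la').$$
It is characterized by the conditions $T^gy\in Y_{\la'}$ and $c(g,y)=(\la')^{-1}t\la$. So it is an $\cF$-measurable function of $y$. Freeness gives three rules:
\begin{itemize}
\item $\gamma_e(y,\la)=(e,\la)$;
\item $\gamma_t(y,\la)\ne\gamma_{t'}(y,\la)$ if $t\ne t'$;
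\item if $\gamma_t(y,\la)=(g,\la')$ and $\gamma_{t'}(T^gy,\la')=(g',\la'')$, then $\gamma_{t't}(y,\la)=(g'g,\la'')$.
\end{itemize}

\noindent{\bf Claim}. Let $(Q',\psi',\delta')$ be a triple for $U$, and let $\eps>0$. There is a finite $\cF$-measurable observable $\omega$, refining $1_Y$, such that each good model $(\s,\xi)$ of $T$ gives a $(Q',\psi',\delta')$-model $(\tau,\hat\xi)$ of $U$ on a set $\hat V$ with the following properties:
\begin{enumerate}
\item $\hat V$ and $\tau$ depend only on $\s$ and $\omega\circ\xi$;
\item $\big||\hat V|-|V|\big|\le\eps|V|$;
\item if $\xi(v)\in Y$, then $(v,e)\in\hat V$ and $\hat\xi(v,e)=\xi(v)$.
\end{enumerate}

\begin{proof}[Proof of the Claim]
Let $Q_1\subset\La$ be a finite symmetric set containing $e$, $Q'$ and $Q'Q'$. Let $\eta>0$ be small. Below, the constants implied by $O(\eta)$ are absolute.

Choose a finite set $\La_0\ni e$ with $\sum_{\la\notin\La_0}\mu(Y_\la)<\eta$. Since $U$ preserves measure, there is a finite set $G_0\ni e$ such that, for each $t\in Q_1$,
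$$\text{the set }\{(y,\la)\in\hat X:\ \gamma_t(y,\la)\notin G_0\times\La_0\}\text{ has measure less than }2\eta.$$
Let $\omega(x)$ record, for each $\la\in\La_0$, whether $x\in Y_\la$. If so, let it also record, for each $t\in Q_1$, the value $\gamma_t(x,\la)$ when this lies in $G_0\times\La_0$, and a symbol $*$ otherwise. Define
$$\hat V=\{(v,\la)\in V\times\La_0:\ \xi(v)\in Y_\la\},\qquad\hat\xi(v,\la)=U^\la\xi(v).$$
For $t\in Q_1$, define a partial map of $\hat V$ by $\tau_t(v,\la)=(\s(g)v,\la')$, provided that $\gamma_t(\xi(v),\la)=(g,\la')$ lies in $G_0\times\La_0$ and $(\s(g)v,\la')\in\hat V$.

Apply Lemma \ref{L:basic} to the observables $\omega$ and $\psi'\circ U^\la$, for $\la\in\La_0$, and to their join. In good models $|\hat V|=(1+O(\eta))|V|$, and the distribution of $\psi'\circ\hat\xi$ is within $O(\eta)$ of $\psi'_*\mu$. Moreover, for all but $\eta|V|$ points $(v,\la)\in\hat V$, the following hold for all $g,g'\in G_0$:
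\begin{itemize}
\item $\s(e)v=v$, $\ \s(g')\s(g)v=\s(g'g)v$, and $\s(g)v\ne\s(g')v$ if $g\ne g'$;
\item each of these observables takes the same value at $\xi(\s(g)v)$ as at $T^g\xi(v)$.
\end{itemize}

Fix $t,t'\in Q_1$ with $t't\in Q_1$. Outside a subset of $\hat X$ of measure $6\eta$, the three values $\gamma_t$, $\gamma_{t'}\circ U^t$ and $\gamma_{t't}$ lie in $G_0\times\La_0$. In good models, $(\xi(v),\la)$ falls in this subset for $O(\eta)|V|$ points of $\hat V$. Therefore, at all but $O(\eta)|V|$ points of $\hat V$, the three rules above give
$$\tau_e=\mathrm{id},\qquad\tau_{t'}\tau_t=\tau_{t't},$$
with both sides defined. In the same way, for distinct $t,t'\in Q_1$ we have $\tau_t\ne\tau_{t'}$ at all but $O(\eta)|V|$ points. With a similar number of exceptions we also have
$$\psi'(\hat\xi(\tau_t(v,\la)))=\psi'(U^{\la'}\xi(\s(g)v))=\psi'(U^{\la'}T^g\xi(v))=\psi'(U^t\hat\xi(v,\la)).$$

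The map $\tau_t$ is injective on the set where $\tau_{t^{-1}}\tau_t=\mathrm{id}$, and this set omits $O(\eta)|V|$ points. Extend its restriction to this set to a permutation $\tau(t)$ of $\hat V$, by a rule fixed in advance. Put $\tau(t)=\mathrm{id}$ for $t\notin Q_1$. If $\eta$ is small enough in terms of $\delta'$ and $\eps$, then $(\tau,\hat\xi)$ is a $(Q',\psi',\delta')$-model satisfying (1)--(3).
\end{proof}

We may assume that $h(U)<\infty$. Fix a real number $b>h(U)$, a finite observable $\phi$ with $N$ values, and $0<\eps<1/4$. Choose a finite set $G_1\subset G$ with $\mu(\bigcup_{g\in G_1}T^gY)>1-\eps$, and put
$$\phi'=(\phi\circ T^g)_{g\in G_1}.$$
Since $h(U,\phi')<b$, there is a triple $(Q',\psi',\delta')$ whose models over any fixed $\tau$ give at most $\exp(b|\hat V|)$ maps $\phi'\circ\hat\xi$. Apply the Claim to this triple.

Fix $\s$ and consider the good models $(\s,\xi)$ of $T$. They give at most $\exp((C+\eps)|V|)$ maps $\omega\circ\xi$. Each of these determines $\hat V$ and $\tau$, and so leaves at most $\exp((b+\eps|b|)|V|)$ possibilities for $\phi'\circ\hat\xi$.

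By Lemma \ref{L:basic}, all but $2\eps|V|$ vertices $v$ have the following two properties. There is $g\in G_1$ with $\xi(\s(g)^{-1}v)\in Y$. For every such $g$, the value $\phi(\xi(v))$ is the $g$-coordinate of $\phi'(\hat\xi(\s(g)^{-1}v,e))$. Thus $\phi\circ\xi$ differs in at most $2\eps|V|$ places from a map determined by $\omega\circ\xi$ and $\phi'\circ\hat\xi$. It follows that
$$h(T,\phi)\le C+\eps+b+\eps|b|+\vartheta_N(2\eps).$$
Let $\eps\to0$, take the supremum over $\phi$, and let $b$ decrease to $h(U)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}
Choose $S$, choose $R$ by Lemma \ref{L:relators}, and define $C$ by (\ref{E:C}). This constant depends only on $G$ and $d$. We may assume that $T$ and $U$ act on the same space with the same orbits. The standard hypotheses hold, and the orbit cocycle takes values in $\La\le\GL_d(\CC)$. Theorem \ref{thm:count} supplies the hypotheses of Proposition \ref{P:rebuild}, so $h(T)\le h(U)+C$. For the last assertion, exchange $T$ and $U$.
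\end{proof}

\subsection{Proof of Theorem \ref{thm:bernoulli}}

\begin{proof}
If $\shent(K)=\shent(L)$, then the two shifts are measurably conjugate \cite{Sew22}.

For the converse we use a standard fact (see \cite[\S1]{BTD}). If free actions $T$ and $U$ of $G$ are OE, then so are $T\times M^G$ and $U\times M^G$, for every probability space $M$. Indeed, a point of either product is a point $x\in X$ together with an independent $M$-valued labeling of the orbit of $x$, and its orbit is obtained by moving $x$ while keeping the labeling fixed.

Suppose that $K^G$ and $L^G$ are OE and $\shent(K)>\shent(L)$. Then $\shent(L)<\infty$. Choose $M$ with $\shent(M)=\shent(K)-\shent(L)\in(0,\infty]$. By \cite{Sew22}, $K^G$ is conjugate to $L^G\times M^G$. So $L^G\times M^G$ is OE to $L^G$.

Taking products with $(M^k)^G$ shows that $(L\times M^{k+1})^G$ is OE to $(L\times M^k)^G$ for every $k$. By induction, $(L\times M^k)^G$ is OE to $L^G$. Theorem \ref{thm:main} now gives
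$$\shent(L)+k\,\shent(M)\le\shent(L)+C\qquad\text{for all }k\in\NN.$$
This is impossible, because $\shent(M)>0$.
\end{proof}

\appendix
\section{Open problems}\label{S:open}

\begin{enumerate}
\item Can one take $C=0$ in Theorem \ref{thm:main}? The B\'ezout term in (\ref{E:C}) resembles the usual exponential bound on torsion in homology. Is the best constant related to torsion growth?

\item Does Theorem \ref{thm:bernoulli} hold for all finitely presented non-amenable sofic groups with $\bet=0$? Our argument needs the target of the orbit cocycle to be linear.

\item Is there a version of Theorem \ref{thm:main} with Rokhlin entropy on both sides?

\item Does the question of Bowen and Lin have a positive answer for all finitely generated linear groups with $\bet>0$? In that case the varieties of \S\ref{S:count} can have dimension proportional to $|V|$, and the count depends on the cocycle.
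\end{enumerate}

\begin{thebibliography}{CGMT}

\bibitem[Ada90]{Ada90} S. Adams. Trees and amenable equivalence relations. \emph{Ergodic Theory Dynam. Systems} 10 (1990).

\bibitem[Aus16]{Aus16} T. Austin. Behaviour of entropy under bounded and integrable orbit equivalence. \emph{Geom. Funct. Anal.} 26 (2016).

\bibitem[BJ22]{BJ22} J. Boschheidgen and A. Jaikin-Zapirain. Twisted $L^2$-Betti numbers of sofic groups. arXiv:2201.03268.

\bibitem[BL22]{BL22} L. Bowen and Y. Lin. Entropy for actions of free groups under bounded orbit-equivalence. arXiv:2201.05883.

\bibitem[Bow10]{Bow10} L. Bowen. Measure conjugacy invariants for actions of countable sofic groups. \emph{J. Amer. Math. Soc.} 23 (2010).

\bibitem[Bow11]{Bow11} L. Bowen. Orbit equivalence, coinduced actions and free products. \emph{Groups Geom. Dyn.} 5 (2011).

\bibitem[BTD]{BTD} L. Bowen and R. Tucker-Drob. Superrigidity, measure equivalence, and weak Pinsker entropy. arXiv:1805.03552.

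\bibitem[Cas76]{Cas76} J. W. S. Cassels. An embedding theorem for fields. \emph{Bull. Austral. Math. Soc.} 14 (1976).

\bibitem[CGMT]{CGMT} C. Conley, D. Gaboriau, A. Marks and R. Tucker-Drob. One-ended spanning subforests and treeability of groups. arXiv:2104.07431.

\bibitem[FL06]{FL06} D. Farkas and P. Linnell. Congruence subgroups and the Atiyah conjecture. In \emph{Groups, rings and algebras}, Contemp. Math. 420, 2006.

\bibitem[Ful98]{Ful98} W. Fulton. \emph{Intersection theory}, second edition. Springer, 1998.

\bibitem[GS15]{GS15} D. Gaboriau and B. Seward. Cost, $\ell^2$-Betti numbers and the sofic entropy of some algebraic actions. arXiv:1509.02482.

\bibitem[HJK21]{HJK21} B. Hayes, D. Jekel and S. Kunnawalkam Elayavalli. Vanishing first cohomology and strong 1-boundedness for von Neumann algebras. arXiv:2110.12324.

\bibitem[JKL02]{JKL02} S. Jackson, A. Kechris and A. Louveau. Countable Borel equivalence relations. \emph{J. Math. Log.} 2 (2002).

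\bibitem[Ker13]{Ker13} D. Kerr. Sofic measure entropy via finite partitions. \emph{Groups Geom. Dyn.} 7 (2013).

\bibitem[KL11]{KL11} D. Kerr and H. Li. Bernoulli actions and infinite entropy. \emph{Groups Geom. Dyn.} 5 (2011).

\bibitem[KL21]{KL21} D. Kerr and H. Li. Entropy, Shannon orbit equivalence, and sparse connectivity. \emph{Math. Ann.} 380 (2021); arXiv:1912.02764.

\bibitem[L\"uc94]{Luc94} W. L\"uck. Approximating $L^2$-invariants by their finite-dimensional analogues. \emph{Geom. Funct. Anal.} 4 (1994).

\bibitem[L\"uc02]{Luc02} W. L\"uck. \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}. Springer, 2002.

\bibitem[OW80]{OW80} D. Ornstein and B. Weiss. Ergodic theory of amenable group actions. I. The Rohlin lemma. \emph{Bull. Amer. Math. Soc.} 2 (1980).

\bibitem[Pop07]{Pop07} S. Popa. Cocycle and orbit equivalence superrigidity for malleable actions of $w$-rigid groups. \emph{Invent. Math.} 170 (2007).

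\bibitem[Pop08]{Pop08} S. Popa. On the superrigidity of malleable actions with spectral gap. \emph{J. Amer. Math. Soc.} 21 (2008).

\bibitem[PS12]{PS12} J. Peterson and T. Sinclair. On cocycle superrigidity for Gaussian actions. \emph{Ergodic Theory Dynam. Systems} 32 (2012).

\bibitem[RW00]{RW00} D. Rudolph and B. Weiss. Entropy and mixing for amenable group actions. \emph{Ann. of Math.} 151 (2000).

\bibitem[Sew22]{Sew22} B. Seward. Bernoulli shifts with bases of equal entropy are isomorphic. \emph{J. Mod. Dyn.} 18 (2022).

\bibitem[Shl16]{Shl16} D. Shlyakhtenko. Von Neumann algebras of sofic groups with $\beta_1^{(2)}=0$ are strongly 1-bounded. arXiv:1604.08606.

\bibitem[TD20]{TD20} R. Tucker-Drob. Invariant means and the structure of inner amenable groups. \emph{Duke Math. J.} 169 (2020).

\end{thebibliography}

\end{document}
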